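\documentclass{amsart}

\usepackage{amssymb}

\newcommand{\N}{\mathcal{N}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\alg}{\operatorname{Alg}}
\newcommand{\lat}{\operatorname{Lat}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tp}{\operatorname{top}}
\newcommand{\bt}{\operatorname{bot}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\ip}[2]{\langle #1, #2\rangle}
\newcommand{\e}{\epsilon}
\newcommand{\reals}{\mathbb{R}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}

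\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Every Maximal Nest is the Lattice of an Operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the attainability problem for infinite totally ordered lattices.
Every maximal nest in a separable Banach space is the full lattice of
invariant subspaces of a nuclear operator, and every infinite compact subset
of the line occurs as the order type of such a lattice on every separable
infinite-dimensional Banach space. We then determine the stable ideals of a
continuous nest algebra in which the generic operator has no invariant
subspaces outside the nest, and we show that on Hilbert space the spectrum
can be prescribed along with the nest.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{Rosenthal} and \cite{RadjaviRosenthal} a lattice is called
attainable if it is isomorphic to the lattice $\lat T$ of invariant subspaces
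of a bounded operator $T$. When $\lat T$ is totally ordered, $T$ is called
unicellular, and it is an old problem to decide which totally ordered
lattices are attainable. The classical examples are the Volterra operator,
whose lattice is ordered like $[0,1]$ \cite{Brodskii,Donoghue}, and
Donoghue's weighted shift, of type $\omega+1$ \cite{Donoghue}. Harrison and
Longstaff \cite{HarrisonLongstaff} attained $\omega+\omega+1$, and Domar
\cite{Domar} attained the integers with two endpoints adjoined. The widest
result known to us is that of Barr\'{\i}a and Davidson \cite{BarriaDavidson}.
Among other examples they attained the types $\alpha+L+\beta^*$, where
$\alpha$ and $\beta$ are countable ordinals and $L$ is taken from the short
list of types known before. As far as we are aware the general problem has
remained open, even on Hilbert space.

Ringrose \cite{Ringrose62} showed that every compact operator on a complex
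Banach space leaves some maximal nest invariant. In Theorem~\ref{thm:main} we
prove the converse in its strongest form: every maximal nest in a separable
Banach space is \emph{equal} to $\lat T$ for some nuclear operator $T$. In
Section~\ref{sec:order} we deduce that, on any separable infinite-dimensional
Banach space, an infinite chain is attainable if and only if it is order
isomorphic to a compact subset of $\reals$. In Section~\ref{sec:ideals} we
show that the generic element of a non-zero stable ideal of a continuous nest
algebra is unicellular exactly when the ideal lies in the Jacobson radical.
In Section~\ref{sec:spectra} we show that on infinite-dimensional Hilbert
space any maximal nest and any plane continuum are the lattice and the
spectrum of a single operator. We do not treat finite chains on
infinite-dimensional spaces, or other nests with an infinite-dimensional
atom. An operator with such a lattice would induce an operator without
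non-trivial invariant subspaces on that atom.

The setting of Section~\ref{sec:ideals} comes from Orr's work \cite{Orr} on stable (that is,
closed and automorphism invariant) ideals. Orr describes each such ideal as
the set of operators whose diagonal compressions tend to zero along a net of
families of intervals, and so turns questions about operators into questions
about refining and interlocking intervals. In place of a formula for a
unicellular operator, we look for one inside an ideal of a similar kind. A dense
set of elements of the ideal have zero diagonal on a finite partition. After
refining the partition, a small perturbation links its intervals into a
single Jordan chain, and the Baire Category Theorem completes the argument.
The theorems of \cite{Orr} themselves are used only in
Section~\ref{sec:ideals}.

Two other debts should be recorded. The use of compactness to select finitely
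many polynomials, which carry all vectors of a given set close to a target
and survive later perturbations, comes from the constructions of Enflo
\cite{Enflo} and Read \cite{Read}. Also, de Branges's ordering theorem
\cite{deBranges} is a much earlier source of totally ordered families of
subspaces. It seems likely that it could give another route to the existence
statement on Hilbert space, although we have not seen this carried out and we
make no use of it.

\section{Preliminaries}

We fix a non-zero separable Banach space $X$, which may be real or complex
until the end of Section~\ref{sec:order}. Subspaces are closed. A nest is a
chain of subspaces which contains $0$ and $X$ and is closed under
intersections and closed spans. For a member $N$ of a nest, $N_-$ is the
closed span of the smaller members. An atom is a pair $L<M$ with no member
strictly between them; we then call $M$ the successor of $L$. The maximal
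chains of subspaces are exactly the nests with $\dim M/L=1$ for every atom
\cite{Ringrose62}. We fix such a maximal nest $\N$, and write $\alg\N$ for
the algebra of operators leaving its members invariant. Background on nests
can be found in \cite{DavidsonBook}.

For $y\in X$ and $f\in X^*$, the operator $y\otimes f$ sends $x$ to $f(x)y$.
The annihilator of $N$ in $X^*$ is $N^\perp$. A set is residual if it
contains a dense $G_\delta$.

\begin{defn}
A partition is a finite chain $0=N_0<N_1<\dots<N_n=X$ in $\N$, and the pairs
$(N_{i-1},N_i)$ are its blocks. An operator $T$ has zero diagonal on this
partition if $TN_i\subseteq N_{i-1}$ for $1\le i\le n$. Write $\Z$ for the
set of operators having zero diagonal on some partition, and put
\[
  \F:=\spn\{y\otimes f : y\in N,\ f\in N^\perp \text{ for some } N\in\N\}.
\]
\end{defn}

Zero diagonals persist under refinement. Hence $\Z$ is an ideal of $\alg\N$
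consisting of nilpotent operators, and $\F\subseteq\Z$.

\begin{defn}
The top of a non-zero vector $x$, written $\tp(x)$, is the smallest member of
$\N$ containing $x$. The bottom of a non-zero functional $f$, written
$\bt(f)$, is the largest member of $\N$ on which $f$ vanishes.
\end{defn}

\begin{lem}\label{lem:countable}
There is a countable set $\C\subseteq\N$ such that whenever $N<M$ in $\N$
there are $C,C'\in\C$ with $N\le C<C'\le M$.
\end{lem}

\begin{proof}
Take $(x_n)$ dense in the unit ball of $X$. The function
$h(N):=-\sum_n2^{-n}\dist(x_n,N)$ is strictly increasing on $\N$, so there
are only countably many atoms. Let $\C$ be a countable set which contains
both ends of every atom and for which $h(\C)$ is dense in $h(\N)$. If there
is an atom between $N$ and $M$, use its ends. Otherwise we can choose
$N<L_1<L<L_2<M$, and then take $C,C'\in\C$ with $h(C)$ close to $h(L_1)$ and
$h(C')$ close to $h(L_2)$.
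\end{proof}

We keep $\C$ fixed. Note that each $N\in\N$ is the closed span of the members
of $\C$ which it contains. We now give a countable family of open conditions
which together force $\lat T=\N$.

\begin{defn}\label{def:U}
For $y\in X$, $f\in X^*$ and an integer $k\ge1$, put
\[
  B(f,k):=\{x\in X:\norm{x}\le1,\ |f(x)|\ge1/k\}.
\]
Let $\U(y,f,k)$ be the set of operators $T$ for which there is a finite set
$\PP$ of polynomials, all vanishing at $0$, such that
\[
  \sup_{x\in B(f,k)}\ \min_{p\in\PP}\ \norm{p(T)x-y}<1/k .
\]
(An empty supremum is $0$.) We call $\PP$ a witness for $T$.
\end{defn}

Since $\PP$ is finite and $T\mapsto p(T)$ is norm continuous, $\U(y,f,k)$ is
norm open.

\begin{defn}
A test family is a countable set $\T\subseteq X\times X^*$ such that, for
every $x\ne0$, the closed span of
$\{y:(y,f)\in\T\text{ for some $f$ with }f(x)\ne0\}$ contains $\tp(x)_-$.
\end{defn}

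\begin{lem}\label{lem:test}
Let $\T$ be a test family. If $T\in\alg\N$ belongs to $\U(y,f,k)$ for all
$(y,f)\in\T$ and all $k$, then $\lat T=\N$.
\end{lem}

\begin{proof}
Let $x$ be a unit vector and let $M$ be the smallest invariant subspace of
$T$ containing $x$. Then $M\subseteq\tp(x)$. If $(y,f)\in\T$ and $f(x)\ne0$,
then $x\in B(f,k)$ for all large $k$, and so $y\in M$. Thus
$M\supseteq\tp(x)_-$. Either $\tp(x)_-=\tp(x)$, or else $\tp(x)_-$ has
codimension one in $\tp(x)$ and does not contain $x$. In both cases
$M=\tp(x)$. Every invariant subspace is the closed span of the cyclic
subspaces it contains, and therefore belongs to $\N$.
\end{proof}

\begin{rem}\label{rem:jordan}
We shall use the following piece of linear algebra several times. Suppose
that an operator has a strictly upper triangular matrix in a finite basis
$e_1,\dots,e_n$, with no zero on the superdiagonal. If the last non-zero
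coordinate of a vector is the $j$th, then the orbit of that vector spans
$\spn\{e_1,\dots,e_j\}$.
\end{rem}

\section{Attaining a Maximal Nest}\label{sec:main}

To place given vectors and functionals in one Jordan chain we need their
tops, and their bottoms, to be distinct. The first two lemmas provide a
sufficient supply with this property.

\begin{lem}\label{lem:vectors}
There is a countable set $V$ of non-zero vectors with distinct tops such that
$V\cap N$ has dense span in $N$ for every $N\in\N$.
\end{lem}

\begin{proof}
Suppose that a finite set with distinct tops has been chosen, and let
$C\in\C$, $y\in C$ and $\e>0$. We enlarge the set so that $y$ is within $\e$
of the span of its members lying in $C$.

If $y=0$, stop. If $\tp(y)$ has not been used, adjoin $y$ and stop. Otherwise
$\tp(y)=\tp(e)=:N$ for a vector $e$ already chosen. If $N_-<N$, subtract from
$y$ the multiple of $e$ which brings it into $N_-$. If $N_-=N$, replace $y$
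by an arbitrarily close vector in a smaller member of $\N$. Then repeat. The
top decreases strictly at each repetition and only finitely many tops have
been used, so the process stops, and the total error can be kept below $\e$.

Carry this out in turn for all triples $(C,y,1/k)$, where $C\in\C$, $y$ runs
through a countable dense subset of $C$, and $k\ge1$. The resulting set $V$
has the required property for all $C\in\C$, and hence for all $N\in\N$.
\end{proof}

The argument for functionals is a little different, since a functional need
not be a norm limit of functionals with larger bottoms when its own bottom
has no successor.

\begin{lem}\label{lem:functionals}
There is a countable set $W$ of non-zero functionals with distinct bottoms
such that, whenever $N\in\N$ and $x\notin N$, some $f\in W\cap N^\perp$ has
$f(x)\ne0$.
\end{lem}

\begin{proof}
For each $C\in\C$ choose a countable set $G_C\subseteq C^\perp$ which
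separates the points of $X/C$. Starting from the empty set, we perform the
following countably many tasks one after another. Each adjoins at most one
functional.

(a) There is one task for each $C<C'$ in $\C$ with $\dim C'/C=\infty$, each
$g\in G_{C'}$, and each $k\ge1$. As $\N$ is maximal, it has infinitely many
members between $C$ and $C'$. So we can find $C\le L<M\le C'$ such that no
bottom used so far lies in $[L,M)$. Take $h\in L^\perp\setminus M^\perp$ with
$\norm{h}<1/k$, and adjoin $g+h$. Its bottom lies in $[L,M)$.

(b) There is one task for each $C\in\C$ and $g\in G_C$. As long as $g\ne0$
and $\bt(g)$ both has a successor and is the bottom of a functional $f$
already chosen, subtract from $g$ the multiple of $f$ which makes it vanish
on that successor. The bottom increases strictly each time, so this stops. If
the final $g$ is non-zero and its bottom is unused, adjoin it.

Let $W$ be the set obtained, and let $x\notin N$. Choose $C\in\C$ with
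$N\le C<\tp(x)$. Suppose first that some $C'\in\C$ satisfies $C<C'<\tp(x)$
and $\dim C'/C=\infty$. There is a $g\in G_{C'}$ with $g(x)\ne0$, and for
large $k$ task (a) supplies a member of $W\cap C^\perp$ which does not vanish
at $x$.

Now suppose there is no such $C'$. By Lemma~\ref{lem:countable}, $\dim M/C$
is then finite whenever $C\le M<\tp(x)$, and it follows that every member of
$[C,\tp(x))$ has a successor. Take $g\in G_C$ with $g(x)\ne0$, and assume for
a contradiction that all of $W\cap C^\perp$ vanishes at $x$. The subtractions
in task (b) do not change $g(x)$. So the final $g$ is non-zero at $x$, and
its bottom lies in $[C,\tp(x))$ and has a successor. The subtractions must
therefore have stopped because this bottom was unused. Thus the final $g$
belongs to $W\cap C^\perp$, which is a contradiction.
\end{proof}

Fix $V$ and $W$, and put
\[
  \T_0:=\{(e,f)\in V\times W:\tp(e)\le\bt(f)\},\qquad
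  \F_0:=\spn\{e\otimes f:(e,f)\in\T_0\}.
\]
Then $\F_0\subseteq\F$. Moreover $\T_0$ is a test family. Indeed, if
$N<\tp(x)$ then some $f\in W\cap N^\perp$ has $f(x)\ne0$, and $(e,f)\in\T_0$
for every $e\in V\cap N$.

\begin{defn}
A frame consists of a partition $0=N_0<\dots<N_n=X$ together with vectors
$e_i\in V\cap N_i$ and functionals $f_i\in W\cap N_{i-1}^\perp$ such that
$f_i(e_i)\ne0$ for $1\le i\le n$.
\end{defn}

\begin{rem}\label{rem:frame}
In a frame, $e_i\notin N_{i-1}$, so the $e_i$ are linearly independent. Also
$(e_i,f_j)\in\T_0$ if and only if $i<j$. For if $i<j$ then
$\tp(e_i)\le N_i\le N_{j-1}\le\bt(f_j)$. Conversely, if $(e_i,f_j)\in\T_0$
then $N_{i-1}<\tp(e_i)\le\bt(f_j)<N_j$, which gives $i\le j$, and $i\ne j$
because $f_j(e_i)=0$.
\end{rem}

\begin{lem}\label{lem:frame}
Any finite subsets $V'\subseteq V$ and $W'\subseteq W$ are included among the
vectors and functionals of a single frame.
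\end{lem}

\begin{proof}
Form the partition consisting of $0$, $X$, the tops of the members of $V'$
and the bottoms of the members of $W'$. Refine it by inserting one new member
into each block which is not an atom. In the refined partition, assign each
$e\in V'$ to the block with upper end $\tp(e)$, and each $f\in W'$ to the
block with lower end $\bt(f)$. No block receives two vectors or two
functionals.

If a block $(L,M)$ receives both a vector $e$ and a functional $f$, then
neither of its ends is new, and so it is an atom. Thus $M$ is spanned by $L$
and $e$. Since $f$ vanishes on $L$ but not on $M$, we have $f(e)\ne0$. If the
block receives only a functional $f$, Lemma~\ref{lem:vectors} gives
$e\in V\cap M$ with $f(e)\ne0$. If it receives only a vector $e$,
Lemma~\ref{lem:functionals} gives $f\in W\cap L^\perp$ with $f(e)\ne0$. If it
receives neither, choose $e\in V\cap M$ outside $L$ and then choose $f$ in
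the same way.
\end{proof}

\begin{prp}\label{prp:dense}
Let $T_0\in\F_0$, $(e,f)\in\T_0$ and $k\ge1$. There is an $S\in\F_0$ such
that $T_0+\delta S\in\U(e,f,k)$ for all but finitely many scalars $\delta$.
\end{prp}

\begin{proof}
Take a frame which includes $e$, $f$, and the vectors and functionals in an
expression for $T_0$. By Remark~\ref{rem:frame} we have $e=e_a$ and $f=f_b$
with $a<b$, and $T_0$ is a linear combination of the $e_i\otimes f_j$ with
$i<j$. Put $S:=\sum_{j=2}^ne_{j-1}\otimes f_j\in\F_0$. For all but finitely
many $\delta$,
\[
  T:=T_0+\delta S=\sum_{i<j}c_{ij}\,e_i\otimes f_j
  \qquad\text{with } c_{j-1,j}\ne0 \text{ for } 2\le j\le n.
\]

Let $x$ be a vector, and suppose that $j\ge2$ is the largest index with
$f_j(x)\ne0$. Then $Tx\in\spn\{e_1,\dots,e_{j-1}\}$, and the coefficient of
$e_{j-1}$ is $c_{j-1,j}f_j(x)\ne0$. This applies in particular to $x=e_j$,
and $Te_1=0$. So $T$ acts on $\spn\{e_1,\dots,e_n\}$ as in
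Remark~\ref{rem:jordan}. Now if $f(x)\ne0$ then $j\ge b>a$, and the orbit of
$Tx$ spans a space containing $e_a$. We have shown:
\begin{equation}\label{eq:exact}
  \text{if $f(x)\ne0$, then $p(T)x=e$ for some polynomial $p$ with $p(0)=0$.}
\end{equation}

It remains to make do with finitely many polynomials. The map
$\Lambda x:=(f_1(x),\dots,f_n(x))$ is onto the space of scalar $n$-tuples,
because the matrix $(f_j(e_i))$ is triangular with non-zero diagonal. Let
$\Gamma$ be a linear right inverse of $\Lambda$. Since $T$ vanishes on
$\ker\Lambda$, we have $p(T)=p(T)\Gamma\Lambda$ whenever $p(0)=0$. The set
\[
  D:=\{\lambda: |\lambda_j|\le\norm{f_j}\text{ for all }j,\
      |\lambda_b|\ge1/k\}
\]
is compact and contains $\Lambda(B(f,k))$. By \eqref{eq:exact} it is covered
by the open sets $\{\lambda:\norm{p(T)\Gamma\lambda-e}<1/(2k)\}$, where
$p(0)=0$. A finite subcover provides a witness for $T$.
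\end{proof}

\begin{thm}\label{thm:main}
Let $\N$ be a maximal nest in a separable real or complex Banach space. Then
there is a nuclear operator $T$ with $\lat T=\N$.

More precisely, let $\I$ be any Banach space of operators whose norm
dominates the operator norm and which contains $\F_0$ as a dense subspace.
Then $\{T\in\I:\lat T=\N\}$ is residual in $\I$.
\end{thm}

\begin{proof}
Clearly $\I\subseteq\alg\N$. For $(e,f)\in\T_0$ and $k\ge1$ the set
$\I\cap\U(e,f,k)$ is open in $\I$, and it is dense by
Proposition~\ref{prp:dense}. There are countably many of these sets, so their
intersection is a dense $G_\delta$. By Lemma~\ref{lem:test} each of its
members has lattice $\N$. For the first assertion, take $\I$ to be the
closure of $\F_0$ in the Banach space of nuclear operators.
\end{proof}

\begin{cor}
A nest in a separable complex Banach space is the lattice of a compact
operator if and only if it is maximal.
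\end{cor}

\begin{proof}
The lattice of a compact operator contains a maximal nest \cite{Ringrose62},
and must equal that nest if it is totally ordered. The converse is
Theorem~\ref{thm:main}.
\end{proof}

\begin{rem}\label{rem:hilbert}
If $X$ is reflexive, Lemma~\ref{lem:functionals} shows that $W\cap N^\perp$
has norm dense span in $N^\perp$. Together with Lemma~\ref{lem:vectors}, this
shows that $\F_0$ is norm dense in $\F$. Thus each $\U(e,f,k)$ with
$(e,f)\in\T_0$ meets $\F$ in a dense set, and the generic element of the norm
closure of $\F$ has lattice $\N$.
\end{rem}

\begin{eg}
For $1\le p<\infty$ the subspaces $\ell^p(A)$ of $\ell^p(\mathbb{Q})$, with
$A$ running through all initial segments of $\mathbb{Q}$, form a maximal nest
ordered like the Cantor set. They are therefore precisely the invariant
subspaces of some nuclear operator.
\end{eg}

\section{Order Types}\label{sec:order}

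After Theorem~\ref{thm:main}, attaining an abstract chain on $X$ only
requires a maximal nest in $X$ of the right order type. In this section we
construct such nests and obtain the following result.

\begin{thm}\label{thm:order}
Let $X$ be a separable infinite-dimensional Banach space. For an infinite
totally ordered set $\mathcal{L}$ the following are equivalent:
\begin{enumerate}
\item $\mathcal{L}$ is isomorphic to $\lat T$ for some operator $T$ on $X$.
\item $\mathcal{L}$ is isomorphic to $\lat T$ for some nuclear operator $T$
      on $X$.
\item $\mathcal{L}$ is isomorphic to a compact subset of $\reals$.
\end{enumerate}
\end{thm}

The construction imitates the passage from the Haar functions to the
normalized characteristic functions of dyadic intervals.

\begin{lem}\label{lem:fdd}
Let $X$ be infinite-dimensional with a finite-dimensional Schauder
decomposition, and let $K\subseteq\reals$ be infinite and compact. Then $X$
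has a maximal nest order isomorphic to $K$.
\end{lem}

\begin{proof}
Listing Auerbach bases of the summands one after another gives a biorthogonal
system $(u_n,g_n)_{n\ge0}$ with all norms at most some constant $c$. The
operators $P_n:=\sum_{i\le n}u_i\otimes g_i$ converge strongly to the
identity along a subsequence. Limits of $P_n$ below are taken along this
subsequence.

Let $a=\min K$ and $b=\max K$. Call $[s,t]$ a gap if $s<t$ are in $K$ and
$(s,t)\cap K=\emptyset$. Choose a sequence $r_1,r_2,\dots$ of distinct points
which is dense in $K\cap(a,b)$ and includes all endpoints of gaps other than
$a$ and $b$. The points $r_1,\dots,r_n$ cut $[a,b]$ into closed intervals,
which we call the cells of stage $n$. Each gap is a cell of all sufficiently
late stages, and each cell which is not a gap is eventually cut.

Put $e_{[a,b]}:=u_0$ and $f_{[a,b]}:=g_0$. When $r_n$ cuts the cell $J$ into
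$J^+$ and $J^-$, put
\[
  e_{J^\pm}:=\frac{e_J\pm u_n}{\sqrt2},\qquad
  f_{J^\pm}:=\frac{f_J\pm g_n}{\sqrt2}.
\]
By induction all these have norm at most $3c$, the pairs $(e_J,f_J)$ of any
one stage are biorthogonal, and $P_n=\sum_Je_J\otimes f_J$, summed over the
cells of stage $n$. Since $e_J=(e_{J^+}+e_{J^-})/\sqrt2$, and likewise for
$f_J$, we have $f_J(e_{J'})=0$ for any two cells with disjoint interiors.

Suppose that $J_n$ is a cell of stage $n$, that the $J_n$ decrease, and that
none of them is a gap. Then they are cut infinitely often, and each cut after
stage $i$ divides $f_{J_n}(u_i)$ by $\sqrt2$. As the $f_{J_n}$ are bounded
and the $u_i$ have dense span,
\begin{equation}\label{eq:vanish}
  f_{J_n}(x)\,e_{J_n}\longrightarrow0\qquad\text{for every }x\in X.
\end{equation}

For $t\in K$ define
\[
  N_t:=\{x: f_J(x)=0\text{ for every cell }J\subseteq[t,b]\}.
\]
Then $N_a=0$, $N_b=X$, and $e_J\in N_t$ whenever $J\subseteq[a,t]$. If $s<t$
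in $K$ then $[s,t]$ either contains a gap or lies in $K$. In both cases it
contains a cell $J$, and $e_J\in N_t\setminus N_s$. So $t\mapsto N_t$ is
strictly increasing. The formula for $P_n$ shows that, for any cell
$J=[s,t]$ of stage $n$,
\begin{equation}\label{eq:cell}
  P_nx-f_J(x)e_J\in N_s\qquad\text{for all }x\in N_t.
\end{equation}

If $[s,t]$ is a gap, letting $n\to\infty$ in \eqref{eq:cell} gives
$\dim N_t/N_s=1$. If $t$ is a limit of $K$ from below, let $J_n=[s_n,t_n]$ be
the cell of stage $n$ with $s_n<t\le t_n$. It is not a gap, so
\eqref{eq:vanish} and \eqref{eq:cell} show that $N_t$ is the closure of
$\bigcup_{s<t}N_s$. If $t$ is a limit of $K$ from above, the cells with
$s_n\le t<t_n$ show in the same way that $\bigcap_{s>t}N_s=N_t$. Thus
$\{N_t\}$ is a nest whose atoms are one-dimensional.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:order}]
Trivially (2) implies (1). If (1) holds then $\lat T$ is a nest, and so is
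compact in its order topology. The proof of Lemma~\ref{lem:countable} did not
use maximality, so it provides a set $\C$ for this nest. For each pair $C<C'$
in $\C$, the monotone form of Urysohn's Lemma \cite{Nachbin} gives a
continuous increasing function into $[0,1]$ which is $0$ at $C$ and $1$ at
$C'$. A sum of these with summable positive weights is continuous and
strictly increasing, and (3) follows.

Now let $K\subseteq\reals$ be infinite and compact, with extremes $a$ and
$b$. By Theorem~\ref{thm:main} it is enough to find a maximal nest in $X$ of
type $K$. Suppose first that $K\cap[a,t]$ and $K\cap[t,b]$ are both infinite
for some $t\in K$. Johnson and Rosenthal \cite{JohnsonRosenthal} proved that
every separable Banach space $X$ has a subspace $Y$ such that both $Y$ and
$X/Y$ have finite-dimensional Schauder decompositions (see also
\cite[Section~1.g]{LT}). If either is finite-dimensional then $X$ itself has
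such a decomposition, and Lemma~\ref{lem:fdd} applies. Otherwise take a
maximal nest of type $K\cap[a,t]$ in $Y$, followed by the preimage of a
maximal nest of type $K\cap[t,b]$ in $X/Y$.

Suppose there is no such point, and let $t$ be a limit point of $K$. If
$K\cap[t,b]$ is finite, with $d+1$ points, then $K\cap[a,s]$ is finite for
all $s<t$ in $K$, and so $K$ has type $\omega+d+1$. Take a subspace $Y$ of
codimension $d$ and a linearly independent sequence with dense span in $Y$.
The spans of its initial segments, followed by a maximal chain from $Y$ to
$X$, form the nest we need. In the remaining case $K$ has type
$d+1+\omega^*$ for some $d\ge0$. Take $Y$ of dimension $d$ and a linearly
independent sequence of functionals $g_n$ with common kernel $Y$. Use a
maximal chain in $Y$ together with the subspaces $\bigcap_{i<n}\ker g_i$.
\end{proof}

\section{Stable Ideals}\label{sec:ideals}

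In this section $\N$ is a continuous nest on a separable complex Hilbert
space $H$, and we ask how far the genericity in Theorem~\ref{thm:main}
extends beyond the compact operators. We identify subspaces with their
projections, and write $v^*$ for the functional $\ip{\cdot}{v}$.

We need three known results. First, Ringrose \cite{Ringrose65} proved that
$T\in\alg\N$ belongs to the Jacobson radical $\R$ if and only if
$\norm{\sum_j\Delta_jT\Delta_j}$ can be made arbitrarily small, where the
$\Delta_j=N_j-N_{j-1}$ are the block projections of a partition. Second, all
continuous nests on separable Hilbert spaces are similar
\cite{Larson,Davidson84}. The third result is Orr's. One family of intervals
of $\N$ refines another if each interval of the first lies in an interval of
the second. A stable net is a set of such families which is directed by
refinement and invariant under the order automorphisms of $\N$.

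\begin{thm}[{\cite[Theorems 3.18 and 4.1, Example 3.9]{Orr}}]\label{thm:orr}
Each non-zero stable ideal of $\alg\N$ has the form
\[
  \I_\Omega=\Bigl\{T\in\alg\N:
     \lim_{P\in\Omega}\sup_{E\in P}\norm{ETE}_{\mathrm{ess}}=0\Bigr\}
\]
for a stable net $\Omega$. For stable nets, $\I_\Omega\subseteq\I_{\Omega'}$
if and only if each member of $\Omega$ is refined by a member of $\Omega'$.
The net of finite partitions gives the radical.
\end{thm}

In the next three lemmas $H=L^2[0,1]$ and $\N$ consists of the subspaces
$N_t=L^2[0,t]$. Note that every finite rank operator in $\Z$ belongs to $\F$,
as one sees by compressing it to pairs of blocks. The first lemma replaces
Proposition~\ref{prp:dense}. The operator $T_0$ may now have infinite rank,
so we insert a stretch of Jordan chain long enough to outlast it.

\begin{lem}\label{lem:gap}
Let $T_0\in\Z$, let $y\in N_s$ and $f\in N_t^\perp$ with $s<t$, and let
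$k\ge1$. Then there are $K\in\F$ of arbitrarily small norm with
$T_0+K\in\U(y,f,k)$.
\end{lem}

\begin{proof}
Choose a partition which contains $N_s$ and $N_t$ and on which $T_0$ has zero
diagonal. Let $\Delta_1,\dots,\Delta_m$ be its block projections, and fix $a$
so that the $a$th block lies in $[s,t]$. Then $y=\sum_{j<a}\Delta_jy$ and
$f=\sum_{j>a}f\circ\Delta_j$. Let $0<\eta<1/(2km)$.

We subdivide each block into finitely many intervals, and write
$\Pi_j\le\Delta_j$ for the projection onto the corresponding step functions.
Divide the $a$th block into $m+1$ intervals. For $j=a-1,\dots,1$ in turn,
divide the $j$th block so finely that
\[
  \norm{(\Delta_j-\Pi_j)y}<\eta\quad\text{and}\quad
  \norm{(\Delta_j-\Pi_j)T_0\Pi_i}<\eta\quad(j<i\le a).
\]
For $j=a+1,\dots,m$ in turn, divide the $j$th block so finely that
\[
  \norm{f\circ(\Delta_j-\Pi_j)}<\eta\quad\text{and}\quad
  \norm{\Pi_iT_0(\Delta_j-\Pi_j)}<\eta\quad(a\le i<j).
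\]
This is possible because the projections already chosen have finite rank. Put
\[
  T_1:=T_0-\sum_{j<i\le a}(\Delta_j-\Pi_j)T_0\Pi_i
          -\sum_{a\le i<j}\Pi_iT_0(\Delta_j-\Pi_j).
\]
Then $T_1-T_0\in\F$ and $\norm{T_1-T_0}\le m^2\eta$. Also $T_1$ has zero
diagonal on the same partition, so $T_1^m=0$. By construction,
\begin{equation}\label{eq:invariant}
  T_1\Pi_i=\sum_{j<i}\Pi_jT_0\Pi_i\quad(i\le a),\qquad
  \Pi_iT_1=\sum_{j>i}\Pi_iT_0\Pi_j\quad(i\ge a).
\end{equation}

List the normalized characteristic functions of all the small intervals from
left to right as $w_1,\dots,w_n$. Let those in the $a$th block be
$w_{r+1},\dots,w_q$, so that $q=r+m+1$. Put
\[
  E_i:=\spn\{w_1,\dots,w_i\},\qquad
  G:=H\ominus\spn\{w_{r+1},\dots,w_n\}.
\]
By \eqref{eq:invariant}, $T_1$ leaves $E_q$ and $G$ invariant, and hence also
$E_r=E_q\cap G$. The operator $S:=\sum_{i\ge2}w_{i-1}\otimes w_i^*$ lies in
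$\F$, leaves $E_q$ invariant, and maps $G$ into $E_r$. Choose
$0<\delta<\eta$ so that $T:=T_1+\delta S$ satisfies
$\ip{Tw_i}{w_{i-1}}\ne0$ for all $i\ge2$. Since $\ip{Tw_i}{w_j}=0$ for
$j\ge i$, Remark~\ref{rem:jordan} applies to the action of $T$ on $E_q$, and
to its action on $H/G$ with basis $w_{r+1},\dots,w_n$. Moreover $T$ and $T_1$
induce the same operator on $G/E_r$, and so $T^mG\subseteq E_r$.

Let $x\in B(f,k)$. As $m\eta<1/k$, we have $\Pi_jx\ne0$ for some $j>a$. Thus
$\ip{x}{w_i}\ne0$ for some $i>q$, and there is a polynomial $u$ with
$u(T)x\in w_q+G$. It follows that
\[
  T^mu(T)x\in T^mw_q+E_r\subseteq E_{r+1}\setminus E_r .
\]
The orbit of this vector spans $E_{r+1}$, and $\dist(y,E_r)\le m\eta$. So
there is a polynomial $p$, divisible by $z^m$, with $\norm{p(T)x-y}<1/(2k)$.

Since $T_1^m=0$, the operator $T^m$ has finite rank, and so does $p(T)$. The
last inequality therefore holds throughout a weak neighbourhood of $x$. As
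$B(f,k)$ is weakly compact, finitely many polynomials suffice, and
$T\in\U(y,f,k)$. Finally $\norm{T-T_0}\le(m^2+1)\eta$, and $m$ does not
depend on $\eta$.
\end{proof}

\begin{lem}\label{lem:obstruction}
An ideal of $\alg\N$ which is not contained in $\R$ contains an operator that
is not a norm limit of unicellular operators.
\end{lem}

\begin{proof}
Let $T$ be in the ideal but not in $\R$. By Ringrose's criterion and the
compactness of $[0,1]$, there are $c>0$ and $\tau\in[0,1]$ such that, on one
side of $\tau$, the compression of $T$ to every interval ending at $\tau$ has
norm greater than $c$. Each of these intervals can be shortened slightly at
$\tau$ without losing the inequality. We thus obtain disjoint closed
intervals $J_0,J_1,\dots$ moving monotonically towards $\tau$, and vectors
$u_n,v_n$ supported in $J_n$, with
\[
  \norm{u_n}=1,\qquad\norm{v_n}\le1/c,\qquad\ip{Tu_n}{v_n}=1.
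\]
Both sequences are weakly null, so after passing to a subsequence we may
assume that $\sum_{i\ne j}|\ip{Tu_j}{v_i}|<1/4$.

Choose a unit vector $w_n$ supported between $J_n$ and $J_{n+1}$. For
$n\ge1$, let $w_n^-$ and $w_n^+$ be whichever of $w_{n-1}$ and $w_n$ lie to
the left and to the right of $J_n$, respectively. Then
$A:=\sum_nw_n^-\otimes v_n^*$ and $B:=\sum_nu_n\otimes(w_n^+)^*$ belong to
$\alg\N$, and $\norm{ATB-S}<1/4$, where $S:=\sum_nw_n^-\otimes(w_n^+)^*$.

The operator $S$ is the direct sum of zero and either the unilateral shift or
its adjoint. For $|\lambda|=1/2$, therefore, $S-\lambda$ is Fredholm of
non-zero index, and its inverse in the Calkin algebra has norm $2$. If
$\norm{T'-ATB}<1/4$, it follows that $T'-\lambda$ has non-zero index for all
such $\lambda$. So $T'$ or its adjoint has two distinct eigenvalues, and $T'$
is not unicellular.
\end{proof}

\begin{lem}\label{lem:contains}
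Every non-zero stable ideal contains $\F$.
\end{lem}

\begin{proof}
Let $T\ne0$ belong to the ideal. For some $0<s<t<1$ there are $u\in N_t$ and
$v\in H\ominus N_s$ with $\ip{Tu}{v}=1$. For $y\in N_s$ and $f\in N_t^\perp$
the ideal contains $(y\otimes v^*)T(u\otimes f)=y\otimes f$. Increasing
piecewise linear homeomorphisms of $[0,1]$ induce unitaries which implement
automorphisms of $\alg\N$, so the same holds for every pair $0<s<t<1$. The
span of these rank one operators is dense in $\F$.
\end{proof}

\begin{thm}\label{thm:ideals}
Let $\N$ be a continuous nest on a separable complex Hilbert space, and let
$\I=\I_\Omega$ be a non-zero stable ideal of $\alg\N$, given by the stable
net $\Omega$. The following are equivalent:
\begin{enumerate}
\item $\{T\in\I:\lat T=\N\}$ is residual in $\I$.
\item The unicellular operators in $\I$ are dense in $\I$.
\item $\I\subseteq\R$.
\item Each family in $\Omega$ is refined by a finite partition.
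\end{enumerate}
Conditions \textup{(1)}--\textup{(3)} are equivalent for every closed ideal
containing $\F$.
\end{thm}

\begin{proof}
Conditions (3) and (4) are equivalent by Theorem~\ref{thm:orr}. The other
assertions are invariant under similarity, so we may take $\N$ to be the nest
of the last three lemmas. By Lemma~\ref{lem:contains} we need only consider a
closed ideal $\I\supseteq\F$. Clearly (1) implies (2), and (2) implies (3) by
Lemma~\ref{lem:obstruction}.

Assume (3). For $T\in\I$ the operators $T-\sum_j\Delta_jT\Delta_j$ belong to
$\I\cap\Z$, so Ringrose's criterion shows that $\I\cap\Z$ is dense in $\I$.
Form a test family from the pairs $(y,f)$ in which $y$ and $f$ run through
countable dense subsets of $N_s$ and $N_t^\perp$, for all rational $s<t$. By
Lemma~\ref{lem:gap}, each of the corresponding open sets $\I\cap\U(y,f,k)$ is
dense in $\I$. Now (1) follows from the Baire Category Theorem and
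Lemma~\ref{lem:test}.
\end{proof}

\section{Spectra}\label{sec:spectra}

By the Riesz decomposition, the spectrum of a unicellular operator is a
continuum, that is, a non-empty compact connected set. Foia\c{s} and Williams
\cite{FoiasWilliams} showed that it need not be a single point. We shall see
in Theorem~\ref{thm:spectra} that there is no further restriction, whichever
maximal nest is prescribed. Two lemmas are needed. The first rests on
Herrero's theorem \cite{Herrero} that a normal operator on $\ell^2$ whose
spectrum is connected and contains $0$ is a norm limit of nilpotents.

\begin{lem}\label{lem:blocks}
Let $\Sigma\subseteq\mathbb{C}$ be a continuum containing $0$, let $\PP$ be a
finite set of polynomials, and let $\e>0$. There is a nilpotent operator $Q$
on a finite-dimensional Hilbert space such that:
\begin{enumerate}
\item $\norm{p(Q)}\le\max_\Sigma|p|+\e$ for all $p\in\PP$.
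\item $\norm{(\lambda-Q)^{-1}}\le2/\dist(\lambda,\Sigma)$ whenever
      $\dist(\lambda,\Sigma)\ge\e$.
\item For each $\lambda\in\Sigma$ there is a unit vector $v$ with
      $\norm{(Q-\lambda)v}<\e$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $D$ be a normal operator on $\ell^2$ with spectrum $\Sigma$. By
compactness there is a finite set of unit vectors such that for each
$\lambda\in\Sigma$ one of them satisfies $\norm{(D-\lambda)v}<\e/2$. Any
nilpotent $Q'$ close enough to $D$ has properties (1)--(3), with these
vectors serving in (3). Let $Q$ be the restriction of $Q'$ to the invariant
subspace they generate, which is finite-dimensional. The three properties
pass to $Q$, since $(\lambda-Q')^{-1}$ is a polynomial in $Q'$ for
$\lambda\ne0$.
\end{proof}

\begin{lem}\label{lem:peak}
Let $p$ be a polynomial with $p(0)=0$, and let $d\ge1$ and $\e>0$. There is a
polynomial $\tilde p$, congruent to $p$ modulo $z^d$, with $|\tilde p|<\e$ on
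the disc $|z-1|\le1$.
\end{lem}

\begin{proof}
Put $h(z):=1-z/2$. Then $h(0)=1$, and $|h|<1$ on the rest of the disc. The
polynomial $p_j:=p\cdot\bigl(1-(1-h^j)^d\bigr)$ is congruent to $p$ modulo
$z^d$. On the disc $|p_j|\le2^d|p||h|^j$, and this tends to zero uniformly as
$j\to\infty$ because $p(0)=0$.
\end{proof}

\begin{thm}\label{thm:spectra}
Let $\N$ be a maximal nest on a separable infinite-dimensional complex
Hilbert space, and let $\Sigma\subseteq\mathbb{C}$ be a continuum. Then there
is an operator $T$ with $\lat T=\N$ and $\sigma(T)=\Sigma$.
\end{thm}

\begin{proof}
After an affine change of variable, we may assume that $0\in\Sigma$ and that
$\Sigma$ lies in the disc $|z-1|\le1$. List the triples $(e,f,k)$ with
$(e,f)\in\T_0$ and $k\ge1$ as $(e_n,f_n,k_n)$, $n\ge1$. Starting from
$T_0:=0$, we construct $Q_n,K_n\in\F$, operators $T_n:=T_{n-1}+Q_n+K_n$,
finite sets $\PP_n$ of polynomials, and numbers $\delta_n>0$, such that:
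\begin{enumerate}
\item[(a)] $Q_n$ is supported on a finite-dimensional subspace $H_n$, which
  is orthogonal to $H_j$ and to the ranges of $T_j$ and $T_j^*$ for all $j<n$.
\item[(b)] $\norm{Q_n}\le3$, and $\norm{p(Q_n)}<1/(3k_j)$ for $p\in\PP_j$ and
  $j<n$. On $H_n$, the operator $Q_n$ satisfies (2) and (3) of
  Lemma~\ref{lem:blocks} with $\e=1/n$.
\item[(c)] $\norm{K_n}\le2^{-n}\min\{1,\delta_1,\dots,\delta_{n-1}\}$.
\item[(d)] $\PP_n$ is a witness that $T_n\in\U(e_n,f_n,3k_n)$, and
  $\max_\Sigma|p|<1/(3k_n)$ for $p\in\PP_n$.
\item[(e)] $\norm{p(A)-p(B)}\le1/(3k_n)$ whenever $p\in\PP_n$,
  $\norm{A},\norm{B}\le4$ and $\norm{A-B}\le\delta_n$.
\end{enumerate}

At stage $n$, Lemma~\ref{lem:blocks} and the earlier instances of (d) give a
nilpotent matrix with the properties in (b). We may take it to be strictly
upper triangular, say of size $d$. The subspaces to be avoided in (a) span a
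finite-dimensional space $G$. As $\N$ is infinite, it has a partition into
$d$ blocks, each of dimension greater than $\dim G$. Choose in each
$N_i\ominus N_{i-1}$ a unit vector orthogonal to $G$, let $H_n$ be the span
of these vectors, and let $Q_n$ act on them by the given matrix. Then
$Q_n\in\F$. By Remark~\ref{rem:hilbert} there is a $K_n\in\F$ which satisfies
(c) and puts $T_n$ in $\U(e_n,f_n,3k_n)$. Since $T_n$ is nilpotent,
Lemma~\ref{lem:peak} lets us make the polynomials of a witness small on
$\Sigma$ without changing their values at $T_n$ or at $0$. This gives (d),
and then (e) holds for small $\delta_n$.

Let $Q:=\sum_nQ_n$, an orthogonal direct sum, and let $K:=\sum_nK_n$, which
is compact. Then $T:=Q+K$ is the strong limit of the $T_n$, so $T\in\alg\N$.
Fix $n$ and put $A:=T_n+\sum_{j>n}Q_j=Q+\sum_{j\le n}K_j$. Both $A$ and $T$
have norm at most $4$, and $\norm{A-T}\le\delta_n$ by (c). For $p\in\PP_n$ we
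have $p(0)=0$, so (a) gives $p(A)=p(T_n)+\sum_{j>n}p(Q_j)$, the last sum
being an orthogonal direct sum. By (b) and (e),
\[
  \norm{p(T)-p(T_n)}\le\frac{2}{3k_n}.
\]
Together with (d) this shows that $T\in\U(e_n,f_n,k_n)$. Since $n$ was
arbitrary, Lemma~\ref{lem:test} gives $\lat T=\N$.

If $\lambda\in\Sigma$, then (b) provides unit vectors $v_n\in H_n$ with
$(Q-\lambda)v_n\to0$. They are orthonormal, so $Kv_n\to0$ and
$\lambda\in\sigma(T)$. If $\lambda\notin\Sigma$, then $Q-\lambda$ is
invertible by (b), and so $T-\lambda$ is Fredholm of index zero. Suppose that
$Tx=\lambda x$ for some $x\ne0$. The line through $x$ then belongs to
$\lat T=\N$. Each $T_n$ is nilpotent and leaves this line invariant, so
$T_nx=0$. Hence $Tx=0$ and $\lambda=0\in\Sigma$, a contradiction. Thus
$T-\lambda$ is invertible, and $\sigma(T)=\Sigma$.
\end{proof}

\end{document}
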